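# Treewidth and genus: hardness on cubic graphs and a quasi-polynomial algorithm for planar graphs

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Bodlaender et al. [1] proved that Treewidth is NP-complete on cubic graphs. Bonnet later proved a small inapproximability factor [2], and then NP-hardness of every constant-factor approximation on cubic bipartite graphs [3]. These theorems do not control the genus of the hard instances.

The authors of [1] point out that no NP-hardness is known for bounded genus or excluded minors. They also recall the long-standing question of whether planar treewidth is NP-hard, which was still listed as open in late 2026 [4]. The known algorithms for planar graphs include a 3/2-approximation [5] and the general exact algorithms running in time $n^{O(k)}$ [6] and $2^{O(k^2)}n^{O(1)}$ [7].

We strengthen the theorem of [1] by controlling the genus, and we show that it cannot be pushed down to genus zero unless NP has quasi-polynomial algorithms.

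**Theorem 1.** There is a polynomial-time reduction from Multicoloured Clique with $r$ colours to Treewidth on cubic graphs of genus $O(r^2)$. Hence Treewidth on cubic graphs is both NP-complete and W[1]-hard parameterised by genus, or by Hadwiger number.

**Theorem 2.** Whether an $n$-vertex planar graph has treewidth less than $k$ can be decided in deterministic time $n^{O(\log^2 k)}$, and in zero-error expected time $n^{O(\log k)}$. Hence planar Treewidth is not NP-hard unless $\mathrm{NP}\subseteq \mathrm{DTIME}(2^{O(\log^3 n)})$.

We do not obtain polynomial time for planar graphs, and the case of fixed positive genus remains open.

Theorem 1 uses walls as in [1, 9] and a multi-valued form of the left/right choices of Monien and Sudborough [8]. Theorem 2 uses decompositions by theta graphs [10] and standard submodular uncrossing (see [11]). Its organisation is inspired by Knuth–Bendix completion [12].

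## 2. Proof of Theorem 1

### Equations

Multicoloured Clique is NP-hard and W[1]-hard [13]. Let the colour classes $V_1,\dots,V_r$ partition $[n]$, and put $a(v)=v+rnv^2$. Take variables

- $y_{ij}\in a(V_i)$ for $i\ne j$;
- $u_i\in-(r-1)a(V_i)$;
- $e_{ij}\in\{-a(v)-a(w): vw\text{ is an edge between }V_i\text{ and }V_j\}$ for $i<j$.

Impose $u_i+\sum_j y_{ij}=0$ and $e_{ij}+y_{ij}+y_{ji}=0$. Each equation forces equality of the sums, and of the sums of squares, of the vertices involved. So the first kind makes all $y_{ij}$ with the same $i$ equal, and the second makes the chosen vertices adjacent.

After eliminating constants, shifting and scaling, we have $\nu=O(r^2)$ variables $x_i\in\{0=v_{i,0}<\dots<v_{i,n_i}\}$ and $q=O(r^2)$ equations
$$S_c:=\sum_{i\in I_c}x_i=b_c\qquad(1\le c\le q).$$
Each variable occurs at most twice. All numbers are polynomially bounded multiples of $3(q+1)$. Put $M_c=\sum_{i\in I_c}v_{i,n_i}$ and, for $0\le t\le q$,
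$$\beta_i(x)=-\frac{x}{q+1}\sum_{c:\,i\in I_c}(2c-q-1),\qquad E_t=\sum_i\beta_i(x_i)+\sum_{c>t}S_c+\sum_{c\le t}(M_c-S_c).$$
Each $E_t$ is a multiple of 3 and depends only on $S=(S_c)$. The sum $\sum_tE_t$ is constant, and $E_{c-1}-E_c=2S_c-M_c$. Therefore
$$E_t(S)\le E_t(b)+2\text{ for all }t\iff S=b.\tag{1}$$

### The graph

Let $U\ge2$ bound $\sum_cM_c$, $\sum_i\max|\beta_i|$ and all $|E_t(b)|$. Put
$$A=100U,\qquad F=10\nu A,\qquad k=F+\nu A+10U.$$

A *block* of height $h$ is a wall with $h$ rows and $2k+4$ columns, without vertical edges in its first and last columns. Its inner columns form $k+1$ disjoint connected pairs, called *posts*, each meeting every row. A *link* is an edge between row ends of two blocks. Each row end is used at most once.

- The *spine* is a sequence of blocks $L,T_0,C_1,T_1,\dots,C_q,T_q,R$. Block $T_t$ has height $k-2-\nu A-E_t(b)\ge F$, and the others have height $F+U$. Consecutive blocks are joined by $F$ links, from right ends to left ends.
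- *Strand* $i$ is a sequence $L,B_{i,1},\dots,B_{i,n_i},R$, with new blocks of height $2A$. Its connection number $j\in\{0,\dots,n_i\}$ has $A+\beta_i(v_{i,j})$ links. These go from right ends to left ends, except that they use left ends of $L$ and right ends of $R$.
- For $i\in I_c$, add $v_{i,j}-v_{i,j-1}$ *cross links* between left ends of $B_{i,j}$ and left ends of $C_c$.

In a strand block, use middle rows for the strand, top rows for one equation and bottom rows for the other. Draw the spine and the interiors of the strands disjointly in the plane. The remaining links form at most $4\nu$ families. Choose the ends of each family consecutively and in matching order, so that one handle carries the family. The graph is subcubic and has genus at most $4\nu$.

We show that it has a tree decomposition with bags of size at most $k$ exactly when the equations are solvable.

### From a solution to a decomposition

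Let $x_i=v_{i,j_i}$ be a solution. Order the blocks as follows: the $B_{i,j}$ with $j\le j_i$, strand by strand; then the spine; then the rest, strand by strand. Order each block column by column. The bag of a vertex $v$ consists of $v$ and all later vertices that have a neighbour no later than $v$. This is a path decomposition.

Suppose the current block has height $h$. Then $v$, the rows, the links entering on the left and the links leaving on the right account for at most $h+1$ vertices. Each other link with exactly one processed end accounts for at most one. So bags have size at most

- $h+1+\nu A+E_t(b)<k$ in $T_t$;
- $F+\nu A+3U+1<k$ in the other spine blocks;
- $2A+1+2\nu A+3U<k$ in strand blocks.

### From a decomposition to a solution

Let $X$ be a bag, with $|X|\le k$. It *hits* a block if it meets every row. Every block has a post avoiding $X$. So in an unhit block, all rows avoiding $X$ lie in one component of $G-X$, the *component of the block*.

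A link is *cut* if it joins unhit blocks with different components. Then $X$ meets the path through that link between fixed free posts of the two blocks. These paths have disjoint interiors, so
$$|X|\ge(\text{total height of hit blocks})+(\text{number of cut links}).\tag{2}$$

For a block $B$, the connected sets "row $\cup$ post" pairwise intersect. Some bag therefore meets them all, and that bag hits $B$. The nodes hitting $B$ form a subtree $\mathcal T_B$. At any other node, the component of $B$ lies in the branch containing $\mathcal T_B$.

Since $2F>k$, the subtrees of spine blocks are disjoint. Let $P$ be the shortest path from $\mathcal T_L$ to $\mathcal T_R$. Every other spine block $B$ is hit at an inner node of $P$. Otherwise, at the node of $P$ nearest $\mathcal T_B$, the spine would contribute at least $F$ to (2) on each side of $B$.

At an inner node of $P$, the blocks $L$ and $R$ have different components. This already forces a contribution of $F+\nu A-U=k-11U$ from the spine and strands. So no strand block is hit, and exactly one connection of each strand is cut.

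The subtree of a strand block thus lies beyond one end of the interior of $P$. Consequently the cut connection $j_i$ is the same at all inner nodes. Put $x_i=v_{i,j_i}$.

At an inner node hitting $T_t$, no spine connection is cut. So $C_c$ has the component of $L$ for $c\le t$ and that of $R$ for $c>t$. Now (2) gives $E_t(S)\le E_t(b)+2$, and (1) gives $S=b$.

Finally, as in [1], repeatedly contract vertices of degree at most two into a neighbour. This preserves the treewidth, which is at least three, does not increase the genus, and leaves a cubic graph. The Hadwiger number is bounded in terms of the genus. ∎

## 3. Planar treewidth as a linear system

The rest of the paper proves Theorem 2. We may assume that $G$ is simple, 2-connected and embedded in the sphere. By [6] we may also assume $1000\le k\le n$.

Let $\Gamma$ be the vertex–face incidence graph of $G$. It is a simple bipartite plane graph with one quadrilateral face for each edge of $G$. From now on, faces are faces of $\Gamma$. The vertices of $G$ are the *real* vertices of $\Gamma$.

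For a set $Y$ of faces, $\delta Y$ is its set of boundary edges, and $|\delta Y|$ is its *length*. We call $Y$ a *disc* if $\delta Y$ is a cycle. A *chord* of a disc is a path through its interior between two boundary vertices. Components of face sets refer to adjacency across edges.

Put $K=2k+2$ and $d=\lfloor K/100\rfloor$. A closed walk or disc is *light* if its length is at most $K-d$, and *heavy* otherwise.

A *triple* consists of three possibly trivial walks $a,b,c$ with the same ends. Its length is $|a|+|b|+|c|$. It is a *theta* if the walks are internally disjoint paths between distinct vertices. A theta with $t$ real vertices has length $2t$ plus its number of real branch vertices.

For an $\mathbb F_2$-valued function $\chi$ on closed walks, the *relation* of a triple is
$$\chi(ab^{-1})+\chi(bc^{-1})+\chi(ca^{-1})=0.$$
We let $\chi$ depend on the direction of a heavy walk, but not of a light one. When a relation contains two heavy walks, they are directed to agree on their common part. The *face conditions* say that $\chi$ is 1 on the boundary of one fixed face and 0 on the boundary of every other face.

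**Lemma 3.**

(a) If $\operatorname{tw}(G)\ge k$, some direction-independent $\chi$ satisfies the face conditions and the relation of every triple with at most $k$ real vertices.

(b) If $\operatorname{tw}(G)<k$, no $\chi$ satisfies the face conditions and the relations of all thetas with at most $k$ real vertices.

*Proof.* (a) By Seymour and Thomas [14], one can choose a component $\beta(X)$ of $G-X$ for every $|X|\le k$, with $\beta(X')\subseteq\beta(X)$ whenever $X\subseteq X'$. For a closed walk with real vertex set $X$, let $\chi$ be the parity of its crossings with a curve from the fixed face to $\beta(X)$. The three walks of a triple can be evaluated with the same curve, so their values sum to zero.

(b) Take a tree decomposition with bags of size at most $k$. Give each edge of $G$, and thus each face of $\Gamma$, a private leaf containing its ends. Call a disc *good* if its real boundary vertices lie in one bag.

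Let $R$ be a good disc with at least two faces. Consider the subtree spanned by the leaves of the faces of $R$ along $\delta R$. Let $t$ be its node nearest to a bag witnessing goodness. The bag $\Omega$ of $t$ also contains the real vertices of $\delta R$.

Suppose no chord of $R$ has all its real vertices in $\Omega$. Then the faces along $\delta R$ are connected across edges whose real ends avoid $\Omega$. Their leaves all lie in one branch at $t$, a contradiction. So some chord splits $R$ into two good discs, by a theta with at most $k$ real vertices.

Start with the complement of one face and split down to single faces. Each theta has at most two heavy cycles, so the heavy cycles form disjoint chains and can be directed consistently. Summing all the relations shows that $\chi$ sums to zero over the faces. This contradicts the face conditions. ∎

### Geodesics

Compare paths first by length and then by an auxiliary edge weight $\omega$. A cheapest path in $\Gamma$ is a *geodesic*. We need cheapest paths of length at most $K$ to be unique, both in $\Gamma$ and in every graph obtained by deleting the vertices of at most 200 geodesics.

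The standard doubling method (cf. [15]) achieves uniqueness for any polynomial family of subgraphs. Suppose it holds up to length $2^j$. Then there are polynomially many cheapest paths of length at most $2^{j+1}$. A polynomially bounded prime $p$ distinguishes their numbers $\sum_e2^{\operatorname{index}(e)}$. Append $2^{\operatorname{index}(e)}\bmod p$ to $\omega(e)$ as a less significant digit.

Apply this first to $\Gamma$ and then to the family of deletions. The weights are at most $\Lambda=n^{O(\log k)}$. Alternatively, the isolation lemma [16] gives random weights with $\Lambda=n^{O(1)}$, and success can be checked.

Below, **$Q$ denotes a quantity $(n\Lambda)^{O(1)}$ with an absolute exponent.**

**Lemma 4.** In time $Q$ one can construct a linear system over $\mathbb F_2$, and a linear form for any given light closed walk, with the following property. The functions on light walks obtained from solutions are exactly those satisfying the relations of all triples of length at most $2k$ with three light closed walks.

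*Proof.* Introduce an unknown for every light closed walk made of at most $c$ geodesics, where $c$ is a large constant. Impose all the stated relations among these walks.

Let $T(x,y,z)$ be the unknown of a small geodesic triangle. Degenerate triangles vanish. Splitting a quadrilateral along either diagonal shows that the four triangles on four nearby points sum to zero.

For a walk $\pi=v_0\dots v_j$ with $j\le d/2$, put $b(\pi)=\sum_iT(v_0,v_i,v_{i+1})$. The four-point identity gives $b(\pi^{-1})=b(\pi)$. When $\pi$ runs from $x$ to $y$ and $\pi'$ from $y$ to $z$, it also gives
$$b(\pi\pi')=b(\pi)+b(\pi')+T(x,y,z).$$

Cut a light walk into $O(1)$ such subwalks. Its form is the sum of their $b$-values and the unknown of the geodesic polygon through the cut points. Adding a cut point changes both terms by the same triangle. By common refinement, the value does not depend on the cuts.

For a triple, cut its three walks. The $b$-values cancel, and an imposed relation remains. Conversely, the stated relations force these forms, by straightening one subwalk at a time. ∎

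The algorithm will add further valid equations to this system. They account for chains of thetas that pass through heavy cycles.

## 4. Sweeps and descents

For an edge set $S$, put $\|S\|=(|S|,\ \text{number of real vertices of }S,\ \omega(S))$. For face sets $Y'\subseteq Y$, put
$$f(Y)=(\|\delta Y\|,|Y|),\qquad c(Y,Y')=c(Y',Y)=(\|\delta Y\cup\delta Y'\|,|Y|).$$
These vectors in $\mathbb Z^4$ are ordered lexicographically, and *higher* and *lower* refer to $f$. Distinct nested sets have different $f$-values.

Each coordinate of $f$ is submodular. Moreover, coordinatewise, for $Y'\subseteq Y$ and any $M$,
$$c(Y\cap M,Y'\cap M)\le c(Y,Y')+f(M)-f(Y\cup M),\tag{3}$$
$$c(Y\cup M,Y'\cup M)\le c(Y,Y')+f(M)-f(Y'\cap M).\tag{4}$$
The last coordinate is immediate. For the other coordinates of (3), an edge or vertex counted by $c(Y\cap M,Y'\cap M)$ or by $f(Y\cup M)$ lies on the boundary of $Y$, $Y'$ or $M$. If it is counted by both, it lies on the boundaries of both $Y$ and $M$. Complementation gives (4).

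A *state* is a directed cycle, and its $f$-value is that of the disc on its left. Each construction below takes place on one *side* of a state. **On the right side, a face set stands for its complement in $f$, $c$ and $\chi$.** This convention exchanges (3) and (4), so both remain valid.

Let $Y$ lie between discs $R'\subseteq R$. To *round* $Y$, keep its component containing $R'$, then fill all complementary components except the one containing the outside of $R$. The result is a disc. Rounding is monotone and only deletes boundary edges, so it does not increase $f$. It also does not increase $c$ for a nested pair whose rounded boundaries share an edge: either the union loses an edge or neither set changes.

In particular, a minimiser of $f$ between two discs is a disc. It can be found by submodular minimisation.

A *move* is a pair of discs $R\supsetneq R'$ whose boundaries share an edge and for which all components of $R\setminus R'$ are light. These components are its *pieces*, and each is cut off by a chord. A move with one piece is a *step*. A move with several pieces factors into steps whose thetas have fewer edges than $\delta R\cup\delta R'$.

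A *sweep* is a sequence of moves $R_0\supset\dots\supset R_r$. Its *cost* is $\max_i c(R_{i-1},R_i)$. It is *even* or *odd* according to the value of
$$\chi(R_0)+\chi(R_r)+\sum_{\text{pieces }D}\chi(D),\tag{5}$$
where a disc stands for its boundary. A *certificate* is a sweep with both ends light.

A *level* is one of the $Q$ possible cost vectors $B$ with $(B_1,B_2)\le(K,k)$. A theta has at most $k$ real vertices exactly when its cost satisfies this bound.

**Standing assumptions for Sections 4–6.** Fix a level $B$. All sweeps have cost at most $B$. Statements about parity concern a function $\chi$ on states that comes from Lemma 4 on light cycles and makes every step of cost less than $B$ even. The algorithms never use $\chi$.

The *slack* of a state is $B_1$ minus its length. A *descent* is a sweep from a heavy disc $R_0$ such that:

- **(D1)** $f(Y)>f(R_0)$ whenever $R_{r-1}\subseteq Y\subsetneq R_0$;
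- **(D2)** $f(R_r)<f(R_0)$;
- **(D3)** if $R_r$ and $R_0$ have equal length, no set between them is shorter.

A *pre-descent* need only satisfy (D1) and (D2). Its *result* is $R_r$, its *base* is $\delta R_0$, its *top* is $\delta R_{r-1}$, and its *lens* is $R_0\setminus R_{r-1}$. By (D1), every chord has length at most the slack of $R_0$, which is less than $d$.

**Lemma 5.** Two descents from the same side of the same state have equal parity. The same holds for a pre-descent and a descent whose result contains that of the pre-descent.

*Proof.* Write the sweeps as $(R_i)$ and $(R'_j)$. Let $Y$ be a piece or the result of the first. Subdivide $Y$ by the portions of the second sweep's chords, in order. Each portion splits a disc $Z$ into discs $Z_1,Z_2$. For some $j$, its theta lies in $\delta(Y\cap R'_j)\cup\delta(Y\cap R'_{j+1})$. By (3), (D1) and $f(Y)<f(R_0)$,
$$c(Y\cap R'_j,Y\cap R'_{j+1})\le B+f(Y)-f(Y\cup R'_j)<B.$$

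We claim $\chi(Z)=\chi(Z_1)+\chi(Z_2)$. If the theta has length less than $B_1$, then cutting off the shorter of $Z_1,Z_2$ is a step of cost less than $B$, and the claim follows.

Otherwise the theta is the whole union, and $Y$ is the first result and has the length of $R_0$. The two parts are $Y\cap R'_{j+1}$ and $Y\cap D'$ for a piece $D'$ of the second sweep. By (D3),
$$|\delta(Y\cap D')|\le|\delta D'|+|\delta Y|-|\delta(Y\cup D')|\le|\delta D'|.$$
So $Y\cap D'$ is light, and again we have a step of cost less than $B$.

Thus the sum of $\chi$ over the first sweep's pieces and result equals its sum over the common subdivision. The same holds for the second sweep. For the last assertion, the pre-descent's result is not subdivided, so (D3) is not needed for it. ∎

**Lemma 6.** Suppose a sweep starts at a heavy disc, all sets between its ends have length above $2K/3$, and one of them is lower than the start. Then we can compute a descent of no greater cost that consists of steps, has the same start, and stays between these ends. If the sweep was a pre-descent, its parity is preserved.

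*Proof.* Factor the sweep into steps. Stop at the first $R_j$ for which a minimiser $M$ between $R_j$ and $R_0$ is lower than $R_0$. If $M=R_j$, we are done.

Otherwise replace each $R_i$ by the rounding of $R_i\cup M$ and repeat on this smaller interval. By (4), the cost does not increase. The length assumption ensures that consecutive boundaries share an edge and that the pieces are light. The parity statement follows from Lemma 5. ∎

**Lemma 7 (trimming).** Let a descent end in a step with chord $p$. Let $Z$ be a disc between $R_{r-1}$ and $R_0$ with $f(Z)<f(R_{r-1})$. Suppose $\delta Z$ arises from the top by replacing one arc that has no end of $p$ in its interior. Then we can compute a descent with the same start and last chord, a smaller lens, no greater cost, and a result no higher.

*Proof.* Let $M$ minimise $f$ between $R_{r-1}$ and $Z$. By (4), rounding the sets $R_i\cup M$ for $i<r$ gives a sweep to $M$. The path $p$ is still a chord of $M$. Only one arc of the last theta has changed, and the change lowers $f$. So the last cost, the length of the last piece and the $f$-value of the result do not increase. Conditions (D1)–(D3) are inherited. ∎

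If base and top share at least two vertices, the lens is a union of bigons. If the top arc of a bigon has no end of $p$ in its interior, Lemma 7 applies to $R_{r-1}$ together with that bigon, by (D1) and additivity of $f$ along cycles. Repeat this while possible, and factor the moves into steps. We call the outcome *reduced*.

A reduced descent has at most two *active arcs* on its base: the bases of its bigons, and any ends of $p$ on the base. If base and top share at most one vertex, the whole base is active. The remaining arcs, at most two, are *idle*. No chord or lens face meets the interior of an idle arc.

**Lemma 8 (rigidity).** Consider an odd sweep. Let $\pi$ be a path that lies in every $\delta R_{i-1}\cup\delta R_i$, with its inner vertices of degree two there. Suppose $|\pi|\le d/2$, and $|\pi|$ is less than the slack of each heavy end of the sweep. Then $\pi$ is a geodesic.

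*Proof.* Extend $\chi$ to heavy closed walks of length at most $B_1$ by splitting at a repeated vertex and adding the two values. We show by induction on length that this is well defined, and that every triple of length at most $B_1$ satisfies its relation, except possibly a theta of length $B_1$. Shorter thetas do so by the standing assumption.

Two splittings of one closed walk, or a triple with one extra coincidence of vertices, define a multigraph whose at most five edges are subwalks. It has a vertex of degree at least four. Its thetas are therefore proper subgraphs, and they satisfy their relations by induction. Every heavy cycle in it contains its longest edge, which we use to direct these cycles consistently.

A function on cycles that sums to zero on every theta extends linearly to the cycle space [17]. This gives both the agreement of the two splittings and the relation of the triple. A triple with a trivial walk is itself a splitting.

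Now suppose the geodesic $\pi^*$ with the ends of $\pi$ differs from $\pi$. Factor the sweep into steps and substitute $\pi^*$ for $\pi$ everywhere. A theta containing $\pi$ becomes cheaper or ceases to be a theta. A theta not containing $\pi$ comes from a move with several pieces and is shorter than $B_1$. So all the new relations hold, and the modified sum (5) is zero.

Each step has $\pi$ on zero or two of its cycles. Hence $\pi$ lies on an even number of the cycles in (5). By the length assumptions, the substitution changes each of their values by $\chi(\pi\pi^{*-1})$. So the original sum is also zero, a contradiction. ∎

The *scale* $s$ of a descent is the least power of two that is at least the slack of its start. A state is *$s$-deep* if it is light or has slack above $s$. The descent is *deep* if its result is $s$-deep. Its *rank* is $2\log_2s$, plus one if it is deep. There are $O(\log k)$ ranks.

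**Lemma 9 (combination).** Let $\Delta$ be an odd descent and $\Delta^*$ an even descent from opposite sides of a state $C$, both ending in a step. They can be combined into an odd certificate, or into an odd reduced descent starting lower than $C$. In the latter case the rank is at least that of $\Delta$, and it is larger if $\Delta^*$ is deep.

*Proof.* While the higher of the two results, $Y$, is heavy and does not minimise $f$ between $Y$ and its side $R_0$ of $C$, replace it by a minimiser $M$. Do this by rounding the sets $R_i\cup M$. It happens at most once on each side.

The old last piece $D$ has length at most $2\operatorname{slack}(Y)$. For $Y\subseteq Z\subseteq R_0$, applying (D1) to $Z\cup D$ gives $|\delta Z|\ge|C|-|\delta D|$. Therefore
$$\operatorname{slack}(Z)\le3\operatorname{slack}(Y).\tag{6}$$
By (4) and (6), the replacement is a descent. By Lemma 5, its parity is unchanged.

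Reverse the sweep to the higher result and append the other sweep. The joined sweep is odd. If its start is light, it is a certificate.

Otherwise call its starting disc $P$, and write the appended sweep as $(R'_i)_{i\le t}$. For $R'_{t-1}\subseteq Z\subseteq P$, submodularity gives
$$f(Z)\ge f(Z\cup R'_0)+f(Z\cap R'_0)-f(R'_0)\ge f(Z\cup R'_0)\ge f(P).$$
So the joined sweep is a pre-descent. If its result was replaced above, or has the length of $P$, apply Lemma 6. In those cases (6) and submodularity give all intermediate sets length at least $K-6d$. Finally, reduce the descent.

Let $s$ be the old scale. The scale cannot decrease. If both old results were $s$-deep, so is the new start, and the scale increases. If exactly one was $s$-deep and the scale stays $s$, then that result was never replaced and Lemma 6 was not used. The new descent is then deep. ∎

## 5. Plans

We store descents with most of their idle arcs forgotten.

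Let $m$ be the number of faces. Fix an antisymmetric function on directed edges whose sum around each face is $1\bmod m$. Its sum around a cycle is the area on the left, modulo $m$. The *label* of a path consists of its ends, its length, its $\omega$-weight and this sum. There are $Q$ labels.

A *record* is a sweep of steps in which at most two base arcs, met by no chord, are replaced by labelled *gaps*. The labels determine $f$ and $c$ for its cycles and thetas. A state *matches* a record if it arises from the stored base by filling the gaps with paths having those labels. The inner vertices of these paths are *hidden*.

To compute with $O(1)$ gaps, fill them with arbitrary disjoint paths avoiding the stored data and the lens, and use the labels to evaluate $f$ and $c$. Such paths can be found in polynomial time if they exist [18]. Lenses, and pieces without gaps, do not depend on the filling. Within a lens, using labels only shifts $f$ and $c$ by a constant. Candidates that fail any of these checks are discarded.

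The *plan* of a reduced descent of scale $s$ is obtained as follows. In each idle arc longer than $20s$, keep the two *tails* of $10s$ edges at its ends and replace the rest by a gap. The stored inner vertices of the idle arcs form the *frame*.

We require the stored idle paths to split into geodesics of length $\max(1,s/4)$, with possibly a shorter last one. By Lemma 8, every odd reduced descent meets this requirement. The frame is then covered by at most 200 geodesics. The algorithm keeps only plans verified to meet this requirement, the cost bound and (D1)–(D3).

A descent *follows* a record if its start matches the record, all its steps but the last are the first steps of the record, and its last move is a step of one of two kinds:

- the record's next step;
- a step along a *shortcut*, meaning an initial segment of the lexicographically first shortest path with a prescribed first edge and target that otherwise avoids the stored part of the current cycle.

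A record can be followed in only $Q$ ways.

**Lemma 10 (contact).** Let $C$ match a plan of scale $s$. Suppose the first steps of a record with the same stored base avoid the frame and take $C$ to a disc $R$, with no set in between lower than $C$. Suppose $R$ has a chord from a stored non-frame vertex to a hidden vertex, whose theta is shorter than $B_1$. Then a deep descent follows the record, and its last step costs less than $B$.

*Proof.* Take the shortcut with the same first edge and target, stopped at its first hidden vertex. It is a chord of $R$ and is no longer than the given one. Both arcs between its ends contain a tail. So both resulting discs have slack at least $10s$. Cut off the shorter one. ∎

**Lemma 11.**

(a) Given two records, we can list $Q$ plans and certificates in time $Q$. The list includes the outcome of Lemma 9 for all $\Delta,\Delta^*$ that follow the respective records.

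(b) We can list $Q$ plans and certificates in time $Q$. If some step of cost $B$ is odd, the list includes an odd certificate or the plan of an odd descent.

*Proof.* (a) Guess how the records are followed. The stored base arcs and the ends of the last chords cover $C$ except for $O(1)$ arcs, which neither descent touches. Guess their ends and cyclic order. Guess also the new scale $s'$, putting $s'=d$ for a certificate.

Every subpath of length $O(s')$ of an uncovered arc consists of $O(1)$ geodesics. If the arc is not on the last piece of a replaced side, this follows from Lemma 8 for the joined sweep. Otherwise, let $h$ be the slack of the original higher result. By (6), that piece has length at most $6h$. Apply Lemma 8 to the sweep obtained by joining $\Delta$ and $\Delta^*$ before any replacement.

For a certificate we can therefore guess all the uncovered arcs. Otherwise guess those of length at most $20s'$ completely. For each longer one, guess its first and last $10s'$ edges and the label of the remainder. There are $Q$ choices.

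Every last piece in which Lemma 9 minimises $f$ has length at most $2s'$, so it is completely known. Hence the combination and its plan can be computed from the guesses.

(b) An odd step is either a certificate or a pre-descent from its higher end. In the second case, apply Lemma 6 if its ends have equal length, and then reduce. Lemma 8 applies to all three arcs of the theta, so the same guesses suffice. ∎

## 6. Few plans suffice

The next lemma is the heart of the algorithm. The idea is that if the base of one plan touches the base of another from inside its lens, then the first base can be lowered at cost less than $B$. Planar path families without such touches are small.

**Lemma 12.** Let $\mathcal P$ be a list of plans of rank $j$. In time $Q|\mathcal P|^{O(1)}$ we can compute

- a list $\mathcal K$ of at most $Q$ plans, and
- a list $\mathcal E$ of at most $Q|\mathcal P|$ certificates and plans of larger rank.

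If $\mathcal P$ contains the plan of an odd descent from $C$, then at least one of the following holds:

1. An odd descent of rank at least $j$, starting no higher than $C$, follows a member of $\mathcal K$.
2. $\mathcal E$ contains an odd certificate or the plan of an odd descent.

*Proof.* Let $s$ be the scale.

**Refutations.** A *refutation* of a plan $X'$ consists of a side and records $\Sigma,\Sigma'$ on that side that avoid its frame; $\Sigma'$ may be absent. It must have the following property. Every state matching $X'$ has a descent of cost less than $B$ on that side, which either is given by $\Sigma'$, or is deep and follows $\Sigma$. Such a descent is even.

If the side is that of $X'$, delete $X'$. By Lemma 5, it is not the plan of an odd descent.

Otherwise apply Lemma 11(a) to $(X',\Sigma)$ and $(X',\Sigma')$. Put all certificates and all plans of larger rank into $\mathcal E$. If combining $X'$ with $\Sigma'$ gives a plan of rank $j$, replace $X'$ by that plan. If not, delete $X'$.

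This replacement needs no guessing. When the scale stays $s$, all pieces in which we minimise have length at most $2s$, so they contain no gap, and the old tails remain untouched. By Lemma 9, an odd descent with plan $X'$ yields an odd outcome either in $\mathcal E$ or as the replacement, and the replacement starts lower.

We obtain refutations from sweeps of cost less than $B$ that avoid the frame and end lower than they start. Let $\Sigma$ be such a sweep, stopped at the first disc for which the swept interval contains a set lower than the start. If that disc is $s$-deep, put $\Sigma'=\Sigma$. Otherwise get $\Sigma'$ from Lemma 6. If, in a matching state, a hidden vertex is met earlier, Lemma 10 will supply the deep descent. If at some stage no filling of the gaps avoids the sweep, such contact is inevitable; we then break off $\Sigma$ and omit $\Sigma'$.

**Test 1: cheap chords.** Look for a path between two stored base vertices that avoids the frame and is otherwise disjoint from the stored base. Require it to be shorter than the slack and cheaper than both base arcs between its ends. It gives a one-step sweep as above, or meets a hidden vertex as in Lemma 10. So it yields a refutation.

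Suppose no such path exists. Then every active subpath of length at most $\max(1,s/4)$ is the unique cheapest path between its ends in $\Gamma$ minus the frame. Indeed, a cheaper path would have an excursion from the base of the forbidden kind.

**Positions, zones and strips.** For a plan $X$, consider the graph formed by its base and all edges of lens faces. It lies in the annulus between a face outside $R_0$ and a face of $R_{r-1}$. By (D1), no cycle winding around this annulus is shorter than the base. So the lifted base is a shortest path in the universal cover.

Let $\operatorname{pos}$ be position along the lifted base, and define
$$\psi(v)=\min_{a\text{ on the lifted base}}\bigl(\operatorname{pos}(a)+\operatorname{dist}(a,v)\bigr).$$
This function extends $\operatorname{pos}$, changes by at most one along an edge, and increases by the base length in one period. The top is at most $s$ longer than the base, so
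$$\psi(u)\le\psi(v)+s\quad\text{whenever $u$ precedes $v$ on the lifted top.}\tag{7}$$

*Mark* the two ends of the last chord. If the lens is nonempty, also mark a base vertex of the first piece; that piece has length at most $2s$. The *zone* of a mark is the base arc at positions within $3s$ of its $\psi$-value. By (7), zones contain no gaps.

Outside the zones, cut the active arcs at their common vertices with the top. This gives $O(1)$ paths, called *strips*.

The *key* of $X$ consists of its side, starting $f$-value, gap labels, stored idle paths, zones, and the ends and lengths of its strips, in cyclic order. When Test 1 does not apply, the zones are determined by the stored idle paths and $O(1)$ vertices. So there are $Q$ keys.

**Test 2: touches.** Let $X,X'$ have the same key and corresponding strips $\sigma,\sigma'$. We say that $\sigma'$ *touches* $\sigma$ if both of the following hold:

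- They share a nontrivial subpath from $x$ to $x'$, at the same distance from the start in both.
- The strip $\sigma'$ enters at $x$ and leaves at $x'$ by edges off $\sigma$, on the lens side of $\sigma$.

Suppose this happens, and let $\sigma$ occupy positions $[a,b]$. In the cover belonging to $X$, follow $\sigma'$ backwards from $x$ and forwards from $x'$, each until it first meets the base or top. Since the strips have equal length, $\psi\ge a$ on the backward path and $\psi\le b$ on the forward path.

*Case A: the forward path ends on the base after $x'$, or the backward path ends on the base before $x$.* Call this path $\tau$. With a subpath of $\sigma$, it bounds a disc $P$ in the lens. Put $W_0=R_0\setminus P$, and round the chain $W_0\cup R_i$ for $i=r-1,\dots,0$. It ends at $R_0$, which is lower than $W_0$. By (4) and (D1), consecutive sets have cost less than $B+f(W_0)-f(R_0)$.

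*Case B: otherwise.* Both paths end on the top. Indeed, if one ended on the base in the wrong direction, it would enclose the other and force Case A. Let $\tau$ be the subpath of $\sigma'$ between the two endpoints. With an arc of the top, it bounds a disc $P$ in the lens.

By (7), $\psi$ lies in $[a-s,b+s]$ on that arc, so the arc contains no end of the last chord. Each lift of the first piece has $\psi<a$ on its whole boundary, or $\psi>b$ on its whole boundary. The backward or forward path, respectively, then separates it from $P$.

Put $W_0=R_{r-1}\cup P$. If $f(W_0)<f(R_{r-1})$, trim $X$ by Lemma 7, reduce it, and form its new plan. Move it to $\mathcal E$ if its rank increases. Parity is preserved by Lemma 5.

Otherwise round the chain $W_0\cap R_i$ for $i=1,\dots,r-1$. It starts at $W_0$, because $P$ misses the first piece, and it ends lower. By (3) and (D1), consecutive sets again have cost less than $B+f(W_0)-f(R_0)$.

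**Transferring the chain to $X'$.** Unless we trimmed $X$, we now have a monotone chain $W_0,\dots,W_t$. It changes only $P$ and successively replaces $\tau$ by paths $\tau_i$ in the closure of $P$. That closure meets the base of $X$ only within $\sigma$. It therefore avoids the common frame, and also an *anchor*: a path of more than $s$ edges inside a common zone.

Let $C'$ match $X'$, and let $Z$ be its side facing $P$ along $\tau$. Let $J_i$ be the union of the components of $(W_0\triangle W_i)\cap Z$ that contain a face along $\tau$. Let $Y_i$ be the component of $Z\setminus J_i$ along the anchor. The $Y_i$ are nested discs, and
$$\delta Y_i\subseteq(C'\setminus\tau)\cup\tau_i.$$

Compare this with literally substituting $\tau_i$ for $\tau$ in $C'$. For $f(Y_i)$ and for $c(Y_i,Y_{i+1})$, either the first coordinate is strictly smaller than in the literal substitution, or the boundaries are exactly the substituted cycles. The path $\tau$ has the same direction in $C'$ and in $\delta W_0$, and $f(C')=f(R_0)$. Therefore
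$$c(Y_i,Y_{i+1})<B,\qquad f(Y_t)<f(C').$$

Add the chords one at a time, stopping at the first disc lower than $C'$. If a disc about to be cut off is heavy, keep it instead and stop. It misses the anchor, so it is $s$-deep, and the other disc is light. This gives a sweep of cost less than $B$ that avoids the frame.

As long as $J_i$ meets no hidden vertex, this sweep is computable from the stored data. Suppose $J_{i+1}$ is the first to meet one. Some component of $J_{i+1}\cap Y_i$ then meets both a hidden vertex and the stored part of $\delta Y_i$, while avoiding the frame. Its boundary contains a chord of $Y_i$, along $\tau_{i+1}$, from a stored vertex to a hidden one. At that hidden vertex the literal substitution has at least four edge incidences, whereas the chord's theta has three. So the theta is shorter than $B_1$, and Lemma 10 applies.

We have thus obtained a refutation of $X'$.

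**Termination and counting.** Apply the two tests until neither applies. Each operation removes a plan, lowers its start, or shrinks its lens while keeping its start. So there are at most $Q|\mathcal P|$ operations.

Fix a key and one strip position, and form the prefix tree of the remaining strips. Suppose two distinct prefixes have the same length and last edge, and both can be continued by the same two edges. Where the prefixes last merge, one arrives from the lens side of the other. Continue that prefix by the edge nearer the lens side, and the other prefix by the other edge. This gives a touch, which is impossible.

Hence a branching node is determined by its depth, its last edge and two outgoing edges. The tree therefore has polynomially many leaves. Keep one plan for each key and tuple of strips. These form $\mathcal K$, and $|\mathcal K|\le Q$.

Finally, suppose the plan of an odd descent from $C'$ was dropped in favour of $X$. Then $C'$ matches $X$. If the chords of $X$ avoid the hidden vertices, they give a descent of rank $j$ from $C'$. Otherwise stop at the first contact, where Lemma 10 gives a deep descent. In both cases the descent follows $X$, and it is odd by Lemma 5. ∎

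## 7. The algorithm

Start with the system of Lemma 4 and the face conditions. Whenever a certificate is produced, verify it and add the equation saying that (5) is zero. All cycles in that equation are light, so it is a linear equation in our unknowns.

Process the levels $B$ in increasing order, building a library $\mathcal L_B$ of plans for each. First distribute the plans of Lemma 11(b) into pools by rank. Then take the ranks $j$ in increasing order. Let $\mathcal P$ be pool $j$, and repeat the following once for each possible $f$-value of a state of length at most $K$:

1. Apply Lemma 12 to $\mathcal P$. Add $\mathcal K$ to $\mathcal L_B$, and put the plans of $\mathcal E$ into their pools.
2. Apply Lemma 11(a) to every pair of a plan in $\mathcal K$ and a plan from an earlier level's library. The resulting plans of rank $j$ become the new $\mathcal P$. Those of larger rank go into their pools.

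Answer "$\operatorname{tw}(G)<k$" exactly when the final system has no solution.

### Running time

Each library has size $Q$, however large the pools are. So step 2 produces $Q$ plans in total. If $N_j$ is the size of pool $j$, then
$$N_j\le Q\Bigl(1+\sum_{i<j}N_i\Bigr).$$
There are $O(\log k)$ ranks and $Q$ levels, so the total time is $(n\Lambda)^{O(\log k)}$. The two choices of $\Lambda$ give the bounds in Theorem 2.

### Correctness

If $\operatorname{tw}(G)\ge k$, the function of Lemma 3(a) makes every certificate even. So the system is solvable.

Now suppose that $\operatorname{tw}(G)<k$ and that the system has a solution. It defines $\chi$ on light cycles. Extend $\chi$ to heavy states $C$ in increasing order of $f$, as follows. If, for some level $B'$, a descent from $C$ of cost exactly $B'$ follows a plan in $\mathcal L_{B'}$, choose one with $B'$ least. Define $\chi(C)$ so that this *defining descent* is even. If there is none, put $\chi(C)=0$.

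By Lemma 3(b), some step with at most $k$ real vertices is odd. Let $B$ be the least cost of such a step. The standing assumptions now hold for $B$ and $\chi$. No certificate produced by the algorithm is odd, because $\chi$ solves the system. By Lemma 11(b), some pool at level $B$ therefore contains the plan of an odd descent. Take the largest rank $j$ whose pool ever contains one.

Consider an iteration for rank $j$ in which $\mathcal P$ contains the plan of an odd descent. By Lemma 12 and the choice of $j$, an odd descent $\Delta$ of rank at least $j$ follows a plan in $\mathcal K$, and its start $C$ is no higher. Being odd, $\Delta$ has cost exactly $B$. So $C$ has a defining descent $\Delta^*$, of some cost $B'\le B$.

By Lemma 5, $\Delta$ and $\Delta^*$ are on opposite sides. Let $A$ be the left disc of $C$. The last coordinate of a cost is at most $|A|$ for a descent on the left, and greater than $|A|$ for a descent on the right. Hence $B'\ne B$, and $\Delta^*$ follows a plan from an earlier library.

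By Lemmas 9 and 11(a), step 2 produces the plan of an odd descent starting lower than $C$. Its rank is at least $j$, and so equals $j$. Thus every iteration yields an odd descent with a strictly lower start. This cannot continue for as many iterations as there are $f$-values. The contradiction proves Theorem 2. ∎

## References

1. H. L. Bodlaender, É. Bonnet, L. Jaffke, D. Knop, P. T. Lima, M. Milanič, S. Ordyniak, S. Pandey, O. Suchý. Treewidth is NP-complete on cubic graphs. *Electron. J. Combin.* 32(3), P3.36, 2025. arXiv:2301.10031.
2. É. Bonnet. Treewidth inapproximability and tight ETH lower bound. STOC 2025.
3. É. Bonnet. Constant-factor hardness of treewidth and related parameters. arXiv:2612.04558.
4. K. Kühn. Treedepth is NP-hard on planar graphs of maximum degree 3. arXiv:2610.42033.
5. P. Seymour, R. Thomas. Call routing and the ratcatcher. *Combinatorica* 14, 1994.
6. S. Arnborg, D. Corneil, A. Proskurowski. Complexity of finding embeddings in a $k$-tree. *SIAM J. Algebraic Discrete Methods* 8, 1987.
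7. T. Korhonen, D. Lokshtanov. An improved parameterized algorithm for treewidth. STOC 2023.
8. B. Monien, I. H. Sudborough. Min cut is NP-complete for edge weighted trees. *Theoret. Comput. Sci.* 58, 1988.
9. H. L. Bodlaender, D. M. Thilikos. Treewidth for graphs with small chordality. *Discrete Appl. Math.* 79, 1997.
10. V. Bouchitté, F. Mazoit, I. Todinca. Chordal embeddings of planar graphs. *Discrete Math.* 273, 2003.
11. O. Amini, F. Mazoit, N. Nisse, S. Thomassé. Submodular partition functions. *Discrete Math.* 309, 2009.
12. D. Knuth, P. Bendix. Simple word problems in universal algebras. In *Computational Problems in Abstract Algebra*, 1970.
13. M. Fellows, D. Hermelin, F. Rosamond, S. Vialette. On the parameterized complexity of multiple-interval graph problems. *Theoret. Comput. Sci.* 410, 2009.
14. P. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. *J. Combin. Theory Ser. B* 58, 1993.
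15. D. van Melkebeek, G. Prakriya. Derandomizing isolation in space-bounded settings. *SIAM J. Comput.* 48, 2019.
16. K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica* 7, 1987.
17. T. Zaslavsky. Characterizations of signed graphs. *J. Graph Theory* 5, 1981.
18. N. Robertson, P. Seymour. Graph minors XIII: The disjoint paths problem. *J. Combin. Theory Ser. B* 63, 1995.
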